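\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{observation}[thm]{Observation}
\newtheorem{discussion}[thm]{}
\newtheorem*{structure}{Structure of the article}
\theoremstyle{remark}
\newtheorem{Claim}{Claim}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newenvironment{subproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Cap}[1]{\operatorname{cap}(#1)}
\newcommand{\Imp}{\operatorname{Imp}}
\newcommand{\CV}{\operatorname{CV}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
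\newcommand{\Mod}{\operatorname{mod}}
\let\Cap\relax
\newcommand{\cp}{\operatorname{cap}}

\title[Bounded basins of entire functions]{Bounded attracting and parabolic basins of entire functions are Jordan domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F10; secondary 30D05, 30C85.}

\begin{document}

\begin{abstract}
Roesch and Yin proved that bounded attracting and parabolic Fatou components of polynomials are Jordan domains. For transcendental entire functions, this has been known under restrictions on the postsingular set, which usually serve to produce an expanding hyperbolic or orbifold metric. We prove it for every entire function, with no assumption on its growth, its singular values or their orbits. The proof compares each pullback of a puzzle piece with a finite branched covering that contains it, and shows that the inclusion costs only an additive error in capacity. As part of the argument, we obtain a version of the Branner--Hubbard conjecture for arbitrary entire functions.
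\end{abstract}
\maketitle

\section{Introduction}

A basic problem in holomorphic dynamics is to describe the boundaries of Fatou components. For polynomials, Roesch and Yin \cite{RY08,RY22} proved that every bounded component of an attracting or parabolic basin is a Jordan domain, however complicated the rest of the Julia set may be. For transcendental entire functions, two kinds of components are known to behave very differently. An unbounded periodic component that is not a Baker domain never has locally connected boundary; see \cite{BD99} and \cite[Theorem 2.6]{BFR15}. Bounded wandering domains can have almost any shape \cite{Boc21}, and can even form Lakes of Wada \cite{MRW25}. This leaves the question of whether \emph{bounded periodic} components are Jordan domains; compare the questions raised in \cite{MRW25}.

Positive answers have so far relied on control of the postsingular set. They are known for hyperbolic functions \cite{BFR15}, and under weaker conditions such as semihyperbolicity \cite{BM02} or geometric finiteness \cite{ARS22}; see also \cite{BFJK25} for meromorphic maps. Pardo-Sim\'on \cite{Par19} treated strongly postcritically separated functions, whose postsingular set may be unbounded but is discrete in the Julia set, by constructing an expanding orbifold metric. Puzzle techniques, which allow recurrent critical points, have been applied by Qiu and Wang to cosine maps with bounded postcritical set \cite{QW}; see also \cite{QW26}. To our knowledge, the question has remained open even for functions with finitely many singular values. We answer it for all attracting and parabolic components.

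\begin{thm}[Bounded basins are Jordan domains]\label{thm_main}
Let $f$ be an entire function that is not affine, and let $U$ be a bounded Fatou component of $f$ contained in an attracting or parabolic basin. Then $U$ is a Jordan domain.
\end{thm}

The singular set of $f$ may be all of $\C$, and $\partial U$ may contain asymptotic values and recurrent critical points. Together with the result on unbounded components quoted above, the theorem gives a dichotomy.

\begin{cor}[Dichotomy for immediate basins]\label{cor_dich}
Let $U$ be a periodic component of an attracting or parabolic basin of a transcendental entire function. Then the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $U$ is bounded;
\item $U$ is a Jordan domain;
\item $\widehat\C\setminus U$ is locally connected at some finite point of $\partial U$.
\end{enumerate}
\end{cor}

It was recently shown that an entire function has no wandering domain with bounded orbit \cite{DPU26,PRW26}. This gives the next statement.

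\begin{cor}[Components with bounded orbit]\label{cor_orbit}
Let $U$ be a Fatou component of a transcendental entire function $f$ such that $\bigcup_{n\geq0}f^n(U)$ is bounded. Then $U$ is a Jordan domain or is eventually mapped onto a Siegel disc.
\end{cor}

We do not treat Siegel discs. For these the question is open even for polynomials; see \cite{YZZ26} for recent results on transcendental maps with bounded type rotation numbers.

The proof for polynomials meets two obstacles in our setting. There is no basin of infinity from which to build a puzzle. More seriously, the pullback of a puzzle piece may be unbounded and of infinite degree. Our approach resembles the scheme of \cite{Par19}, where $f$ is regarded as a \emph{covering} between two orbifolds and is compared with the \emph{inclusion} of one in the other. Critical points in the Julia set are harmless there, because ramification is bounded along backward orbits. No such orbifold exists for a general function, and we work with one finite orbit segment at a time. Along a segment of first entry the pullbacks are disjoint, and so ramification is bounded whatever the postsingular set is. We cut the pullbacks off near $\partial U$, include the result in a finite branched covering, and show that this inclusion changes capacities by an additive error. The errors do not accumulate. Along the way we prove the following result, which is of independent interest.

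\begin{thm}[Continua with aperiodic itinerary are points]\label{thm_BH}
Let $f$ be an entire function that is not affine, and let $S_1,\dots,S_d\subset\C$ be pairwise disjoint simply connected domains. Let $C\subset J(f)$ be a continuum whose forward orbit lies in a compact subset of $S_1\cup\dots\cup S_d$, and define $\alpha_i$ by $f^i(C)\subset S_{\alpha_i}$. If the sequence $(\alpha_i)$ is not eventually periodic, then $C$ is a point.
\end{thm}

When the $S_a$ are the domains of a proper map onto a larger disc, this is essentially the Branner--Hubbard conjecture \cite{BH92}, proved by Kozlovski and van Strien \cite{KS09} and by Qiu and Yin \cite{QY09}. In Theorem \ref{thm_BH}, no properness or Markov property is assumed.

Several ingredients come from earlier work. The main analytic tool is the Covering Lemma of Kahn and Lyubich \cite{KL09}. The way we combine it with a nest of puzzle pieces follows \cite{KS09,QY09,RY22}, and our nest is a simplified relative of those in \cite{KSS07,AKLS09}. The proof of Proposition \ref{prop_access} adapts an argument of Eremenko and Levin \cite{EL89}; compare also \cite{Prz94}. Summing a loss over disjoint pullbacks is close in spirit to Ye's hyperbolic area method \cite{Ye26}.

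\begin{structure}
In \S\ref{sec_back} we collect facts on capacity and branched coverings. In \S\ref{sec_puzzles} we define puzzles and compare their pullbacks with coverings. \S\ref{sec_continua} contains the main estimate and the proof of Theorem \ref{thm_BH}. In \S\ref{sec_cuts} we construct a puzzle around the boundary of a bounded basin, and in \S\ref{sec_Fatou} we prove Theorem \ref{thm_main} and its corollaries.
\end{structure}

\noindent\textbf{Basic notation.} Throughout, $f$ is an entire function that is not affine, and $J(f)$ is its Julia set. The unit disc is $\D$, and $\CV(P)$ is the set of critical values of a polynomial $P$. For a finite or infinite word $\alpha=\alpha_0\alpha_1\dots$ we write $\alpha[i,e)=\alpha_i\dots\alpha_{e-1}$. Two words are \emph{compatible} if one is a prefix of the other. An integer $s\geq1$ is a \emph{period} of a word $w$ if $w_{l+s}=w_l$ whenever both letters are defined. In particular, the distance between two occurrences of $w$ in a sequence is a period of $w$, and a period of $w$ is a period of each of its subwords.

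\section{Background on capacity and branched coverings}\label{sec_back}

\begin{defn}[Capacity]
Let $Q$ be an open subset of a Riemann surface and let $Y\subset Q$. A \emph{test function} for $(Y,Q)$ is a Lipschitz function $u\colon Q\to[0,1]$ with compact support that equals $1$ on $Y$. Its \emph{energy} is $\int|\nabla u|^2$. The \emph{capacity} $\cp(Y,Q)\in[0,\infty]$ is the infimum of these energies.
\end{defn}

Capacity increases with $Y$ and decreases with $Q$. For Jordan discs $Y\Subset Q$, it equals $1/\Mod(Q\setminus\overline Y)$.

\begin{observation}[Series law]\label{obs_series}
Let $Q_0\supset\dots\supset Q_Z$ be open sets with $\cp(Q_{j+1},Q_j)\leq\mu$ for all $j$. Then $\cp(Q_Z,Q_0)\leq\mu/Z$. Indeed, test functions for the $Z$ pairs have gradients that live on disjoint sets, and we may take their average.
\end{observation}

\begin{lemma}[Bounded capacity implies shrinking]\label{lem_shrink}
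Let $Y_n\subset J(f)$ be connected sets and $Q_n\supset Y_n$ simply connected domains such that $\cp(Y_n,Q_n)$ is bounded. Suppose that there are $b_n\to\infty$ and a bounded set that contains $f^l(Q_n)$ for all $n$ and all $0\leq l<b_n$. Then $\diam Y_n\to0$.
\end{lemma}

\begin{proof}
Otherwise, we may assume that $\diam Y_n>2\epsilon$ for all $n$, and that some points $y_n\in Y_n$ converge to $y\in J(f)$. Let $r_n=\dist(y_n,\partial Q_n)$. For $r_n<r<\epsilon$, the circle of radius $r$ around $y_n$ meets both $Y_n$ and $\C\setminus Q_n$. By the Cauchy--Schwarz inequality, $\cp(Y_n,Q_n)\geq\frac1{2\pi}\log(\epsilon/r_n)$. So $r_n$ is bounded below, and a fixed disc around $y$ lies in $Q_n$ for all large $n$. The iterates of $f$ are uniformly bounded on this disc, which contradicts $y\in J(f)$.
\end{proof}

\begin{thm}[Covering Lemma {\cite{KL09}}]\label{thm_KL}
There is an absolute constant $C_0$ such that, for every $\rho\in(0,1]$ and $D\geq1$, there is $T=T(\rho,D)$ with the following property. Let $F\colon X\to V$ be a proper holomorphic map of degree at most $D$ between conformal discs. Let $B\Subset B'\Subset V$ be simply connected domains, and let $\Lambda\subset\Lambda'$ be components of $F^{-1}(B)$ and $F^{-1}(B')$. If $F|_{\Lambda'}$ has degree at most $D'$, then
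\[
\cp(\Lambda,X)\leq\max\bigl\{T,\ \rho\,\cp(B,B'),\ C_0\rho^{-1}(D')^2\cp(B,V)\bigr\}.
\]
\end{thm}

\begin{remark}
In \cite{KL09} this is stated for Jordan discs and in terms of moduli: if $\Mod(B'\setminus B)>\rho\Mod(X\setminus\Lambda)$ and $\Mod(X\setminus\Lambda)<1/T$, then $\Mod(V\setminus B)<C_0\rho^{-1}(D')^2\Mod(X\setminus\Lambda)$. The version above follows by approximating $B$ from outside, and $B'$ and $V$ from inside, by Jordan discs.
\end{remark}

The next fact is known, see \cite{Ric16}. We include a short proof.

\begin{lemma}[Polynomial models]\label{lem_model}
For every disc $\Delta\subset\C$ there are a polynomial $P$ and a univalent map $h\colon\Delta\to\C$ such that $f=P\circ h$ on $\Delta$.
\end{lemma}

\begin{proof}
Take a closed disc $\Delta'$ containing $\overline\Delta$ in its interior. Let $\omega$ be the monic polynomial whose zeros are those of $f'$ in $\Delta'$, with multiplicity. Write $f=\omega^2f_*+R$, with $f_*$ entire and $R$ a polynomial. Replacing $f_*$ by a Taylor polynomial, we get a polynomial $P$ with $P-f=\omega^2e$, where $e$ and $e'$ are as small as we wish on $\Delta'$. Put $f_t=f+t\omega^2e$ for $0\leq t\leq1$. Then $f_t'/\omega$ is bounded away from zero on $\Delta'$, so the vector field $-\omega^2e/f_t'$ is holomorphic and uniformly small there. Its flow $h_t$ is defined and univalent on $\Delta$ for $0\leq t\leq1$, and $f_t\circ h_t$ does not depend on $t$. Take $h=h_1$.
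\end{proof}

\section{Puzzles and their pullbacks}\label{sec_puzzles}

\begin{defn}[Puzzles]\label{def_puzzle}
A \emph{puzzle} for $f$ consists of pairwise disjoint simply connected domains $S_1,\dots,S_d\subset\C$ and an increasing family of bounded open sets $N(s)$, $1\leq s\leq3$, such that:
\begin{enumerate}[label=(\alph*)]
\item every component of $S_a\cap N(s)$ is simply connected;
\item the set $\Gamma^*=f\bigl(\overline{N(3)}\cap\bigcup_a\partial S_a\bigr)$ does not meet any $S_a$;
\item there is $c_0$ such that, for all $s<s'$, the pair $(N(s),N(s'))$ has a test function $\chi_{s,s'}$ of energy at most $c_0/(s'-s)$.
\end{enumerate}
\end{defn}

Given a puzzle, we fix $P$ and $h$ as in Lemma \ref{lem_model} for a disc containing $N(3)$, and we set
\[
\delta=(\deg P)^{\#\CV(P)}.
\]

\begin{defn}[Chains]
A \emph{chain} is a sequence of domains $Q_0,\dots,Q_t$ such that $Q_t$ is simply connected, different from $\C$ and disjoint from $\Gamma^*$, and such that each $Q_l$ with $l<t$ is a component of
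\[
S_{a_l}\cap N(s_l)\cap f^{-1}(Q_{l+1})
\]
for some $a_l$ and $s_l$. The chain has \emph{overlap} at most $\kappa$ if no point lies in more than $\kappa$ of the domains.
\end{defn}

By the maximum principle, every $Q_l$ is simply connected. The maps $f\colon Q_l\to Q_{l+1}$ need not be proper. The next lemma provides a covering that replaces them.

\begin{lemma}[Including a chain in a covering]\label{lem_cover}
Let $Q_0,\dots,Q_t$ be a chain of overlap at most $\kappa$. There are a conformal disc $X$, a univalent map $\iota\colon Q_0\to X$ and a proper holomorphic map $F\colon X\to Q_t$ such that $F\circ\iota=f^t$ and $\deg F\leq\delta^\kappa$.

Moreover, let $B'\subset Q_t$ be a simply connected domain. Suppose that, for each $v\in\CV(P)$, there are at most $\nu$ indices $l\geq1$ with $v\in Q_l$ and $f^{t-l}(v)\in B'$. Then $F$ has degree at most $\delta^\nu$ on every component of $F^{-1}(B')$.
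\end{lemma}

\begin{proof}
We construct discs $X_l$ and univalent maps $\iota_l\colon Q_l\to X_l$ by descending induction, starting with $X_t=Q_t$ and the identity. Let $R$ be the component of $P^{-1}(Q_{l+1})$ that contains $h(Q_l)$. It is simply connected. The map $\iota_{l+1}\circ P$ is a branched covering of $R$ onto $\iota_{l+1}(Q_{l+1})$, with critical values in the finite set
\[
\Sigma=\iota_{l+1}(\CV(P)\cap Q_{l+1}).
\]
Its degree is at most $\deg P$, and equals one if $\Sigma=\emptyset$.

The inclusion of $\iota_{l+1}(Q_{l+1})\setminus\Sigma$ in $X_{l+1}\setminus\Sigma$ induces an isomorphism of fundamental groups. So our covering extends to a branched covering $P_l\colon X_l\to X_{l+1}$, where $X_l\supset R$, with the same degree and the same critical points. By the Riemann--Hurwitz formula, $X_l$ is a disc. Put $\iota_l=h|_{Q_l}$, so that $P_l\circ\iota_l=\iota_{l+1}\circ f$.

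Let $X=X_0$, $\iota=\iota_0$ and $F=P_{t-1}\circ\dots\circ P_0$. At most $\kappa\cdot\#\CV(P)$ of the factors have degree greater than one, which gives the first bound. A component of $F^{-1}(B')$ has simply connected images in all the $X_l$. The map $P_{l-1}$ is univalent on the image in $X_{l-1}$ unless the image in $X_l$ contains $\iota_l(v)$ for some $v\in\CV(P)\cap Q_l$. In that case $f^{t-l}(v)\in B'$. This gives the second bound.
\end{proof}

\begin{lemma}[Cost of the inclusion]\label{lem_cost}
In the setting of Lemma \ref{lem_cover}, let $Y\subset Q_0$. For each $l<t$, let $\psi_l$ be one of the functions $\chi_{s,s'}$, with compact support in $N(s_l)$ and equal to $1$ on $f^l(Y)$. Let $E$ be the sum of the energies of the \emph{distinct} functions among the $\psi_l$. Then
\begin{equation}\label{eq_cost}
\cp(Y,Q_0)\leq\cp(\iota(Y),X)+\kappa\delta^\kappa E\leq\delta^\kappa\bigl(\cp(f^t(Y),Q_t)+\kappa E\bigr).
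\end{equation}
\end{lemma}

\begin{proof}
Let $w$ be a test function for $(\iota(Y),X)$. On $Q_0$, define
\[
u=\min\{w\circ\iota,\ \psi_0,\ \psi_1\circ f,\ \dots,\ \psi_{t-1}\circ f^{t-1}\}.
\]
Then $u=1$ on $Y$. To see that $u$ has compact support, let $z$ be a limit of points of $Q_0$ at which $u>0$. Then $f^t(z)\in F(\operatorname{supp}w)\subset Q_t$, and $f^l(z)\in\overline{Q_l}\cap N(s_l)$ for $l<t$. Suppose that $f^{l+1}(z)\in Q_{l+1}$. Since $Q_{l+1}\cap\Gamma^*=\emptyset$, we have $f^l(z)\notin\partial S_{a_l}$. So $f^l(z)$ lies in the open set of which $Q_l$ is a component, and hence in $Q_l$. By descending induction, $z\in Q_0$.

The energy of $u$ is at most the sum of the energies on $Q_0$ of the functions in the minimum. Since $\iota$ is univalent, the first one is at most the energy of $w$. By Lemma \ref{lem_cover}, applied to $Q_0,\dots,Q_l$, the map $f^l$ is at most $\delta^\kappa$-to-one on $Q_0$. So the others add up to at most
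\[
\delta^\kappa\sum_{l<t}\int_{Q_l}|\nabla\psi_l|^2\leq\kappa\delta^\kappa E .
\]
This proves the first inequality. The second follows by composing test functions on $Q_t$ with $F$.
\end{proof}

Note that the bounds in \eqref{eq_cost} do not involve the length $t$ of the chain.

\section{Continua with aperiodic itinerary}\label{sec_continua}

A sequence is \emph{recurrent} if each of its prefixes occurs in it infinitely often. A sequence $\alpha$ \emph{accumulates on} $\eta$ if each prefix of $\eta$ occurs infinitely often in $\alpha$.

\begin{lemma}[A nest of words]\label{lem_nest}
Let $\eta$ be a recurrent sequence that is not periodic. Then $\eta$ has prefixes $I_j$ of lengths $n_j=p_0+\dots+p_j$, where $p_0=1$, such that for all $j\geq0$:
\begin{enumerate}[label=(\alph*)]
\item $I_{j+1}$ ends with $I_j$;
\item every period of $I_j$ is at least $p_j$;
\item $p_{j+1}\geq2p_j$, and hence $n_j\leq2p_j\leq p_{j+1}$;
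\item no three of the suffixes $I_j[l,n_j)$, $0\leq l<p_j$, are pairwise compatible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I_0=\eta_0$, and suppose that $I=I_j$, of length $n$, has been defined. Let $p>0$ be the position of the second occurrence of $I$ in $\eta$, and put $H=\eta[0,p+n)$. As $\eta$ is not periodic, there is a least $k\geq1$ such that $H$ does not occur at $kp$. The occurrences of $I$ up to position $kp$ are then exactly $0,p,\dots,kp$. Let $q>kp$ be the next one, and put $H'=\eta[kp,q+n)$. Each of the words $H$ and $H'$ contains $I$ only at its beginning and at its end, and $H\neq H'$. So they are not compatible.

Set $I_{j+1}=\eta[0,q+n)$ and $p_{j+1}=q$. Then (a) holds. So does (c), because $I$ occurs at $0$, $kp$ and $q$.

Suppose that the suffixes of $I_{j+1}$ starting at $l<l'<q$ are compatible. If $l'\leq kp$, then $H'$ occurs at $l+kp-l'<kp$. This is an occurrence of $I$, and hence of $H$, which is impossible. If $l\geq kp$, then $I$ occurs at $l+q-l'\in(kp,q)$, which is also impossible. Hence $l<kp<l'$, and (d) follows.

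Finally, suppose that $s<q$ is a period of $I_{j+1}$. Then the suffixes starting at $0$ and $s$ are compatible, so $kp<s<q$, and $I$ occurs at $s$. This contradiction proves (b).
\end{proof}

\begin{prop}[Recurrent itineraries]\label{prop_rec}
Fix a puzzle for $f$. Let $C\subset J(f)$ be a continuum with $f^i(C)\subset S_{\alpha_i}\cap N(1)$ for all $i\geq0$. Suppose that $\alpha$ accumulates on a recurrent sequence $\eta$ that is not periodic. Suppose also that there are a constant $c_*$ and a prefix $I$ of $\eta$ with the following property.
\begin{enumerate}[label=\textup{(H)}]
\item If $\alpha[i+1,e)$ contains $I$, and $Y\supset f^i(C)$ is a connected set with $f^{l-i}(Y)\subset S_{\alpha_l}\cap N(2)$ for $i\leq l<e$, then $\cp(Y,S_{\alpha_i})\leq c_*$.
\end{enumerate}
Then $C$ is a point.
\end{prop}

\begin{proof}
Take the words $I_j$ from Lemma \ref{lem_nest}, and choose $j_0\geq2$ such that $I$ is a prefix of $I_{j_0-2}$. Fix an integer $Z\geq\max\{2,4C_0\delta^{14}\}$, and let $\sigma\in(0,1)$ satisfy $\sigma^{Z+1}=2/3$. Let $k\geq j_0+Z$. We shall find a pair of domains of depth at least $n_k$ around $C$ whose capacity is bounded independently of $k$. The constants $c_1,c_2,\dots$ below do not depend on $k$.

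\medskip\noindent\emph{The pieces.} Define $r_{k+1}=1$ and $r_j=r_{j+1}+(1-\sigma)\sigma^{k-j}$ for $0\leq j\leq k$. Then $r_0<2$. Put $N_j=N(r_j)$ and $\chi_j=\chi_{r_{j+1},r_j}$. The sets $N_j$ decrease with $j$, and the energy $E_j$ of $\chi_j$ satisfies
\begin{equation}\label{eq_E}
E_j\leq c_1\sigma^{j-k}.
\end{equation}
For $n\geq1$, let $\ell(n)$ be the least $j$ with $n_j\geq n$. For $0\leq j\leq k+1$ and $0\leq i<e$, let $Q_j[i,e)$ be the component containing $f^i(C)$ of
\[
S_{\alpha_i}\cap N_{\min\{j,\ell(e-i)\}}\cap f^{-1}\bigl(Q_j[i+1,e)\bigr),
\]
where $Q_j[e,e)=\C$. These \emph{pieces} decrease as $j$ or $e$ increases. If two pieces intersect, then their words $\alpha[i,e)$ are compatible.

Call $i$ a \emph{$j$-visit} if $I_j$ occurs in $\alpha$ at $i$. There are infinitely many $j$-visits, and any two differ by at least $p_j$. If $i$ is a $(j+1)$-visit, then $i$ and $i+p_{j+1}$ are $j$-visits. Let $\tau_j(i)$ be the first $j$-visit that is at least $i$, and define
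\begin{align*}
L_j(i)&=Q_j[i,\tau_j(i)+n_j),\\
M_j&=\sup\bigl\{\cp\bigl(Q_{j+1}[i,i'+n_j),\,Q_j[i,i+n_j)\bigr):\ i<i'\text{ are $j$-visits}\bigr\}.
\end{align*}

We record that the inner piece is always cut off more tightly than the outer one. Let $m\leq k$, let $i<i'$ be $m$-visits, and put $e=i+n_m$. Then
\begin{equation}\label{eq_margin}
\chi_{\ell(e-l)}=1\quad\text{on }Q_{m+1}[l,i'+n_m)\qquad\text{for }i\leq l<e.
\end{equation}
Indeed, let $j=\ell(e-l)\leq m$. We have $e-l>n_j-p_j$ and $i'-i\geq p_m\geq p_j$. So $i'+n_m-l>n_j$, and the piece lies in $N_{j+1}$.

\begin{Claim}\label{cl_land}
For all $i$ and all $j\leq k$, we have $\cp(L_{j+1}(i),L_j(i))\leq\delta(M_j+E_j)$.
\end{Claim}
\begin{subproof}
Put $\tau=\tau_j(i)$ and consider the chain $Q_j[l,\tau+n_j)$, $i\leq l\leq\tau$. If the pieces with indices $l<l'$ intersected, then $l+\tau-l'$ would be a $j$-visit in $[i,\tau)$. So the overlap is one. The time $i'=\tau_{j+1}(i)+p_{j+1}$ is a $j$-visit greater than $\tau$, and $L_{j+1}(i)=Q_{j+1}[i,i'+n_j)$. For $l<\tau$, the piece $Q_j[l,\tau+n_j)$ is defined using $N_j$, while $Q_{j+1}[l,i'+n_j)\subset N_{j+1}$. Now apply Lemma \ref{lem_cost} with every $\psi_l$ equal to $\chi_j$.
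\end{subproof}

\begin{Claim}\label{cl_start}
For $j_0\leq j\leq j_0+Z$, we have $M_j\leq c_2\sigma^{j-k}$.
\end{Claim}
\begin{subproof}
Let $i<i'$ be $j$-visits and put $e=i+n_j$. Since $i'-i\geq p_j>n_{j-2}$, the word $\alpha[e+1,i'+n_j)$ ends with $I_{j-2}$, and so it contains $I$. By (H),
\[
\cp\bigl(Q_{j+1}[e,i'+n_j),S_{\alpha_e}\bigr)\leq c_*.
\]
Let $R_e=S_{\alpha_e}$. For $i\leq l<e$, let $R_l$ be the component containing $f^l(C)$ of $S_{\alpha_l}\cap N_{\ell(e-l)}\cap f^{-1}(R_{l+1})$. Then
\[
Q_{j+1}[i,i'+n_j)\subset R_i\subset Q_j[i,e).
\]
This chain has $n_j+1$ members, a number that is bounded independently of $k$. The claim follows from Lemma \ref{lem_cost}, \eqref{eq_margin} and \eqref{eq_E}.
\end{subproof}

\begin{Claim}\label{cl_rec}
Let $j_0+Z<m\leq k$ and $m'=m-Z-1$. Then
\[
M_m\leq\tfrac12\max_{m'\leq j<m}M_j+c_3\sigma^{m'-k}.
\]
\end{Claim}
\begin{subproof}
Let $\mu=\max_{m'\leq j<m}(M_j+E_j)$, which we may assume to be finite. Let $i<i'$ be $m$-visits, and put
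\[
e=i+n_m,\qquad t=e-n_{m'},\qquad Y=Q_{m+1}[i,i'+n_m).
\]
Consider the chain $Q_l=Q_m[l,e)$, $i\leq l\leq t$. The times $l<t$ split into $Z+1$ blocks $[e-n_j,e-n_{j-1})$, with $m'<j\leq m$. By Lemma \ref{lem_nest}(a) and (d), no point lies in more than two pieces of the same block. So the overlap is at most $\kappa=2Z+3$. Let $\iota\colon Q_i\to X$ and $F\colon X\to Q_t$ be given by Lemma \ref{lem_cover}.

Since $t$ is an $m'$-visit, we have $Q_t=L_{m'}(t)$. Put
\[
V=L_{m'}(t),\qquad B'=L_{m-2}(t),\qquad B=L_{m-1}(t).
\]
By Claim \ref{cl_land} and Observation \ref{obs_series}, we have $B\Subset B'\Subset V$ and
\begin{equation}\label{eq_BV}
\cp(B,B')\leq\delta\mu,\qquad\cp(B,V)\leq\delta\mu/Z.
\end{equation}
The time $i'+p_m$ is an $(m-1)$-visit, and $i'+p_m\geq i+2p_m\geq e>t$. Hence $\tau_{m-1}(t)+n_{m-1}\leq i'+n_m$, and
\[
f^{t-i}(Y)\subset Q_{m+1}[t,i'+n_m)\subset B.
\]
So $\iota(Y)$ lies in a component $\Lambda$ of $F^{-1}(B)$.

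Next we bound the degree of $F$ over $B'$ independently of $Z$. Fix $v\in\CV(P)$, and consider the times $l$ with $v\in Q_l$ and $f^{t-l}(v)\in B'$. At most four of them belong to the blocks $j=m$ and $j=m-1$. The others lie in $[e-n_{m-2},t]$, an interval of length less than $2p_{m-2}$. If $l<l'$ are two of these, then the point $f^{t-l'}(v)$ and its image under $f^{l'-l}$ both belong to $B'$. So $l'-l$ is a period of the word of $B'$. That word contains $I_{m-2}$, and therefore $l'-l\geq p_{m-2}$. Thus there are at most six such times in total. By Lemma \ref{lem_cover}, $F$ has degree at most $\delta^6$ on each component of $F^{-1}(B')$.

We apply Theorem \ref{thm_KL} with $\rho=1/(2\delta)$, $D=\delta^\kappa$ and $D'=\delta^6$. By \eqref{eq_BV} and the choice of $Z$,
\[
\cp(\iota(Y),X)\leq\cp(\Lambda,X)\leq\max\bigl\{T,\ \mu/2,\ 2C_0\delta^{14}\mu/Z\bigr\}\leq T+\mu/2.
\]
Finally, \eqref{eq_margin} and the first inequality in \eqref{eq_cost} give
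\[
\cp(Y,Q_i)\leq T+\mu/2+\kappa\delta^\kappa\sum_{j=m'+1}^mE_j.
\]
The claim now follows from \eqref{eq_E}.
\end{subproof}

Let $c_4=\max\{c_2,6c_3\}$. We show by induction that $M_m\leq c_4\sigma^{m-k}$ for $j_0\leq m\leq k$. Claim \ref{cl_start} starts the induction. For the inductive step, Claim \ref{cl_rec} gives
\[
M_m\leq\bigl(\tfrac12c_4+c_3\bigr)\sigma^{m'-k}=\tfrac32\bigl(\tfrac12c_4+c_3\bigr)\sigma^{m-k}\leq c_4\sigma^{m-k}.
\]
In particular $M_k\leq c_4$. By Claim \ref{cl_land},
\[
\cp(C,L_k(0))\leq\cp(L_{k+1}(0),L_k(0))\leq\delta(c_4+c_1).
\]
The domain $L_k(0)$ is simply connected, and $f^l(L_k(0))\subset N(2)$ for $l<n_k$. Letting $k\to\infty$, Lemma \ref{lem_shrink} shows that $C$ is a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_BH}]
The hypothesis forces $d\geq2$, so there are Riemann maps $\varphi_a\colon S_a\to\D$. Choose $r<1$ such that the orbit of $C$ lies in $\bigcup_a\{|\varphi_a|<r\}$, and put $N(s)=\bigcup_a\{|\varphi_a|<r^{1/s}\}$. Since $N(3)\Subset\bigcup_aS_a$, this defines a puzzle with $\Gamma^*=\emptyset$. Moreover, $c_*=\max_a\cp(S_a\cap N(2),S_a)$ is finite, so (H) holds for every $I$.

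By Birkhoff's recurrence theorem, $\alpha$ accumulates on some recurrent sequence $\eta$. If $\eta$ is not periodic, then Proposition \ref{prop_rec} applies.

Suppose that $\eta$ has period $q$, and let $k\geq2$. Let $\tau$ be the first occurrence of $\eta[0,kq)$ in $\alpha$. As $\alpha$ is not eventually periodic, there is a first $t\geq\tau+kq$ with $\alpha_t\neq\alpha_{t-q}$. Consider the words $\alpha[l,t+1)$, for $0\leq l\leq t$. Those with $l\leq\tau$ are pairwise incompatible, by the choice of $\tau$. So are those with $\tau\leq l\leq t-q$, since none of them has period $q$ while all their proper prefixes do.

Let $Q_t=S_{\alpha_t}$, and let $Q_l$ be the component of $S_{\alpha_l}\cap N(2)\cap f^{-1}(Q_{l+1})$ containing $f^l(C)$. By the above, this chain has overlap at most $q+2$. Lemma \ref{lem_cost}, with $\psi_l=\chi_{1,2}$, bounds $\cp(C,Q_0)$ independently of $k$. Since $t\geq kq$, Lemma \ref{lem_shrink} shows that $C$ is a point.
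\end{proof}

\section{Cutting the boundary of a bounded basin}\label{sec_cuts}

By the maximum principle, a Fatou component with bounded orbit is simply connected. We begin with a standard consequence of the same principle.

\begin{lemma}[No pinching]\label{lem_pinch}
Let $U$ be a Fatou component whose orbit is bounded, and let $\varphi\colon\D\to U$ be a Riemann map. If two arcs in $\D$ end at different points of $\partial\D$, then their images under $\varphi$ do not end at the same point.
\end{lemma}

\begin{proof}
Otherwise, some crosscut of $\D$ with distinct endpoints is mapped to an arc that, together with a point $\beta\in\partial U$, forms a Jordan curve. The iterates of $f$ are uniformly bounded on this curve, so its interior does not meet $J(f)$. One side of the crosscut is mapped into that interior. Hence $\varphi$ has constant boundary value $\beta$ on an arc of $\partial\D$, which is impossible.
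\end{proof}

For the rest of this section, $U$ is a bounded invariant component of an attracting or parabolic basin of $f$. Let $W$ be the unbounded component of $\C\setminus\overline U$, and let $K=\C\setminus W$. By the maximum principle $f(K)\subset K$, that is,
\begin{equation}\label{eq_incl}
f^{-1}(W)\subset W.
\end{equation}
By Montel's theorem, the interior of $K$ lies in the Fatou set, and so $\partial K=\partial U\subset J(f)$. Let $G$ be the Green function of $W$ with pole at infinity, extended by zero to $K$.

Fix a Riemann map $\varphi\colon\D\to U$. Since $U$ is bounded, $f\colon U\to U$ is proper, and $g=\varphi^{-1}\circ f\circ\varphi$ is a finite Blaschke product of some degree $d$. It is classical that $d\geq2$ and $J(g)=\partial\D$. In the parabolic case, this holds because the hyperbolic distance between $f^n(z)$ and $f^{n+1}(z)$ tends to zero; see \cite{Bar08}. Hence every open arc of $\partial\D$ eventually covers $\partial\D$. Periodic points of $g$ are dense in $\partial\D$, and all but at most one of them are repelling.

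The \emph{impression} $\Imp(\theta)$ is the cluster set of $\varphi$ at $\theta\in\partial\D$. It is a continuum in $\partial U$, possibly a point, and $f(\Imp(\theta))\subset\Imp(g(\theta))$. The union of the impressions over a compact set is compact, and the union over a closed arc is a continuum. Passing to an iterate of $f$ does not change $U$, $K$, $W$, $\varphi$ or the impressions.

\begin{prop}[Access from both sides]\label{prop_access}
All but finitely many periodic points $\zeta\in\partial\D$ of $g$ have the following property. There are $q\geq1$, a point $\beta\in\partial U$, and arcs $\gamma\subset\D$ and $\gamma'\subset W$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\gamma$ ends at $\zeta$, and both $\varphi(\gamma)$ and $\gamma'$ end at $\beta$;
\item $g^q$ fixes $\zeta$ and the germ of $\gamma$ at $\zeta$, and $f^q$ fixes $\beta$ and the germ of $\gamma'$ at $\beta$;
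\item $\beta$ is not on the forward orbit of any critical point of $f$ in $K$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\zeta$ be repelling, of period $p$. Let $\gamma$ be the arc that, in a linearising coordinate at $\zeta$, is a segment perpendicular to $\partial\D$. It is a union of consecutive subarcs $\gamma_n$ of bounded hyperbolic length with $g^p(\gamma_{n+1})=\gamma_n$. Since $U$ is bounded, $\diam\varphi(\gamma_n)\to0$. So the accumulation set of $\varphi(\gamma)$ is connected and consists of fixed points of $f^p$. Hence it is a single point $\beta\in\partial U$. By the Snail Lemma \cite[Lemma 16.2]{Mil06}, the multiplier $\lambda=(f^p)'(\beta)$ satisfies $|\lambda|>1$ or $\lambda=1$.

By Lemma \ref{lem_pinch}, different points $\zeta$ give different points $\beta$. There are finitely many critical points in $K$, so (c) excludes finitely many $\zeta$. If $\lambda=1$ and an attracting petal at $\beta$ meets $K$, then the corresponding cycle of Fatou components lies in $K$. This cycle is bounded, so it contains a critical point. We may therefore also exclude these $\zeta$. If $\lambda=1$ and $\zeta$ has not been excluded, we take for $\gamma'$ a horizontal half-line in the Fatou coordinate of an attracting petal.

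It remains to construct $\gamma'$ when $|\lambda|>1$. We work in a linearising coordinate $z$ at $\beta$, scaled so that $\Delta=\{|z|<1\}$ is a small disc in $\{G<1\}$ whose closure omits $\varphi(0)$. By \eqref{eq_incl}, the map $z\mapsto z/\lambda$ sends $W\cap\Delta$ into itself. Pick $w_0\in W\cap\Delta$ and put $w_n=w_0/\lambda^n$.

The function $G\circ f^p$ is subharmonic and vanishes on $K$. By the maximum principle, $G\circ f^p\leq MG$ on $\{G\leq1\}$ for some $M>1$. Thus $G(w_n)\geq M^{-n}G(w_0)$. The hyperbolic distance in $W\cup\{\infty\}$ from $w_n$ to $\infty$ is therefore
\begin{equation}\label{eq_dist}
d_n=\log\coth\bigl(G(w_n)/2\bigr)=O(n).
\end{equation}

Suppose that the points $w_n$ lie in pairwise different components $\Omega_n$ of $W\cap\Delta$. Let $\theta_n(r)$ be the angular measure of $\Omega_n\cap\{|z|=r\}$. Each circle $\{|z|=r\}$ meets $K$, so the points of $\Omega_n$ on it are within distance $r\theta_n(r)$ of $K$. By Koebe's theorem, the hyperbolic density at these points is at least $c/(r\theta_n(r))$, for a constant $c>0$. The geodesic from $w_n$ to $\infty$ stays in $\Omega_n$ until it reaches $\partial\Delta$. Since $\sum_n\theta_n(r)\leq2\pi$, we obtain for every $m\geq1$ that
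\[
\sum_{n=m}^{2m-1}d_n\geq c\int_{|\lambda|^{-m}}^1\ \sum_{n=m}^{2m-1}\frac1{\theta_n(r)}\,\frac{dr}r\geq\frac{c\log|\lambda|}{2\pi}\,m^3.
\]
This contradicts \eqref{eq_dist} for large $m$.

So two of the points $w_n$ are joined by an arc in $W\cap\Delta$. Among its subarcs whose endpoints have ratio $\lambda^{\pm j}$ for some $j\geq1$, choose a minimal one, $\gamma_*$. By minimality, $\gamma'=\bigcup_{n\geq0}\lambda^{-jn}\gamma_*$ is an arc. It lies in $W$ and ends at $\beta$, and (b) holds with $q=jp$.
\end{proof}

\begin{discussion}[The puzzle associated with $\zeta$]\label{disc_puzzle}
Let $\zeta$ be as in Proposition \ref{prop_access}, and replace $f$ by an iterate so that $q=1$. Let $A_1,\dots,A_d$ be the components of $\partial\D\setminus g^{-1}(\zeta)$, in positive order starting from $\zeta$. For a word $w$ of length $n$, let $A_w$ be the set of $\theta$ with $g^l(\theta)\in A_{w_l}$ for $l<n$. These \emph{arcs of level $n$} are the components of $\partial\D\setminus g^{-n}(\zeta)$. Their lengths tend to zero uniformly, since no arc avoids $\zeta$ under all iterates. We call $\theta$ \emph{regular} if its orbit omits $\zeta$. A regular point has an itinerary, and is determined by it.

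Let $c\neq c'$ be letters, and write $c^n$ for the word consisting of $n$ copies of $c$. The arcs $A_{c^n}$ shrink to $\zeta$ if $c\in\{1,d\}$, and to a point of $A_{cc}$ otherwise. Neither this point nor $\zeta$ lies in $\overline{A_{cc'}}$. So we can fix $m_0\geq2$ with the following property, for all $c\neq c'$. Let $A'_{cc'}$ and $A''_{cc'}$ be the open arcs obtained by extending $A_{cc'}$ at each end by one and by two arcs of level $m_0$, respectively. Then the closure of $A''_{cc'}$ contains neither $\zeta$ nor any point of $A_{c^{m_0}}$.

Let $\theta\in\Theta=g^{-m_0}(\zeta)$. Pull back the germ of $\gamma$ by $g^{m_0}$ to a germ at $\theta$. Its image under $\varphi$ ends at a point $\beta_\theta\in\partial U$ with $f^{m_0}(\beta_\theta)=\beta$. These points are distinct by Lemma \ref{lem_pinch}, and they are not critical points of $f^{m_0}$ by Proposition \ref{prop_access}(c). So we can also pull back the germ of $\gamma'$ to a germ at $\beta_\theta$, which lies in $W$ by \eqref{eq_incl}. Extend these germs, within $U$ and within $W$, to arcs $\Gamma_\theta$ from $\varphi(0)$ to $\infty$ that are pairwise disjoint except for their endpoints. Then $\Gamma_\theta\cap\partial U=\{\beta_\theta\}$, and $f$ maps the germ of $\Gamma_\theta$ at $\beta_\theta$ onto that of $\Gamma_{g(\theta)}$.

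Let $A$ be an open arc of $\partial\D$ with distinct endpoints $\theta,\theta'\in\Theta$. We write $S(A)$ for the complementary component of $\Gamma_\theta\cup\Gamma_{\theta'}$ that contains $\varphi(z)$ for $z$ close to $A$. It is a Jordan domain in the sphere, and disjoint arcs give disjoint domains. For words $w$ of length at most $m_0$, put $S_w=S(A_w)$.

Define a continuous function $\vartheta\colon\C\to[0,\infty]$ to be $-\log|\varphi^{-1}|$ on $U$ and $G$ elsewhere. As $\vartheta$ vanishes on $\Gamma_\theta$ only at $\beta_\theta$, we can choose $\epsilon>0$ such that
\begin{equation}\label{eq_markov}
f^l\bigl(\Gamma_\theta\cap\{\vartheta\leq3\epsilon\}\bigr)\subset\Gamma_{g^l(\theta)}\qquad\text{for }\theta\in\Theta\text{ and }l\leq m_0.
\end{equation}
Put $N(s)=\{\vartheta<s\epsilon\}$, and note that $\partial U\subset N(1)$. The domains $S_1,\dots,S_d$ and the sets $N(s)$ form a puzzle. Indeed, $\widehat\C\setminus N(s)$ consists of two closed discs, containing $\varphi(0)$ and $\infty$. So the complement of $S_a\cap N(s)$ in the sphere is connected, which gives Definition \ref{def_puzzle}(a). By \eqref{eq_markov} we have $\Gamma^*\subset\Gamma_\zeta$, which gives (b). For (c), take piecewise linear functions of $\vartheta$.
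\end{discussion}

\begin{lemma}[Impressions avoid the cuts]\label{lem_avoid}
If $\theta\in A_w$ is regular and $w$ has length at most $m_0$, then $\Imp(\theta)\subset S_w$.
\end{lemma}

\begin{proof}
We have $\Imp(\theta)\subset\overline{S_w}\cap\partial U$, and $f^{m_0}$ maps $\partial S_w\cap\partial U$ to $\beta$. So it suffices to show that $\beta$ lies in the impression of no regular point.

Suppose that $z_k\to\theta$, with $\theta$ regular, and $\varphi(z_k)\to\beta$. Near $\beta$, the map $f$ is an orientation-preserving homeomorphism that preserves each of the two branches of $\Gamma_\zeta$. Hence it preserves each of the two sides of $\Gamma_\zeta$, which belong to $S_1$ and $S_d$. We may assume that all $\varphi(z_k)$ lie in the same one of these, say $S_c$. For each $n$, we then have $\varphi(g^n(z_k))\in S_c$ for large $k$, and so $g^n(\theta)\in A_c$. As the arcs $A_{c^n}$ shrink to $\zeta$, it follows that $\theta=\zeta$, a contradiction.
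\end{proof}

The last lemma of this section provides collars for orbits that stay near a fixed point of $g$ for a long time.

\begin{lemma}[Uniform collars]\label{lem_collar}
There is a constant $c_*$ with the following property. Let $w=a\,c^b\,c'$, where $b\geq1$ and $c\neq c'$. Let $Y$ be a connected set that meets $\Imp(\theta)$ for some regular $\theta\in A_w$. Suppose that
\[
f^l(Y)\subset N(2)\ \text{ for }0\leq l\leq b,\qquad\text{and}\qquad f^b(Y)\subset\overline{S(A'_{cc'})}.
\]
Then there is a simply connected domain $Q\subset S_a$ such that $\cp(Y,Q)\leq c_*$ and $f^l(Q)\subset N(3)$ for $0\leq l<b$.
\end{lemma}

\begin{proof}
Let $Q_b=S(A''_{cc'})$, which is disjoint from $\Gamma_\zeta$ and from $S_{c^{m_0}}$. The set $\overline{S(A'_{cc'})}\cap\overline{N(2)}$ is a compact subset of $Q_b$. As there are finitely many pairs $(c,c')$, the capacity $\cp(f^b(Y),Q_b)$ is uniformly bounded.

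Let $x\in Y\cap\Imp(\theta)$. By Lemma \ref{lem_avoid}, $f^l(x)\in S_{w_l}$. For $l<b$, let $Q_l$ be the component of $S_{w_l}\cap N(3)\cap f^{-1}(Q_{l+1})$ containing $f^l(x)$. If $f^{l+1}(Y)\subset Q_{l+1}$, then $f^l(Y)$ avoids $\partial S_{w_l}$ by \eqref{eq_markov}. Being connected, it then lies in $Q_l$. By descending induction, $Y\subset Q_0$.

Let $1\leq l\leq b-m_0$. Since $f^{m_0-1}(Q_l)\subset S_c$, it follows from \eqref{eq_markov} that $Q_l$ avoids all the arcs $\Gamma_{\theta'}$, $\theta'\in\Theta$. Moreover, $f^l(x)\in S_{c^{m_0}}$ by Lemma \ref{lem_avoid}. So $Q_l\subset S_{c^{m_0}}$, and hence $Q_l\cap Q_b=\emptyset$. By taking forward images, $Q_l\cap Q_{l'}=\emptyset$ whenever $l\geq1$ and $l'-l\geq m_0$. Thus the chain has overlap at most $m_0+1$. The lemma follows from Lemma \ref{lem_cost}, with $\psi_l=\chi_{2,3}$ and $Q=Q_0$.
\end{proof}

\section{Results on the topology of Fatou components}\label{sec_Fatou}

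We keep the notation of \S\ref{sec_cuts} and show that every impression is a point. We are free to choose $\zeta$, and to pass to an iterate, according to the impression under consideration.

\begin{prop}[Preperiodic impressions]\label{prop_per}
If $\xi\in\partial\D$ is eventually periodic under $g$, then $\Imp(\xi)$ is a point.
\end{prop}

\begin{proof}
A continuum that is mapped to a point by an iterate of $f$ is a point. So we may assume that $\xi$ is periodic. Choose $\zeta\neq\xi$ as in Proposition \ref{prop_access}, pass to an iterate that also fixes $\xi$, and construct the puzzle of \ref{disc_puzzle}. Then $\xi$ is regular, with constant itinerary $aaa\dots$. Since $\xi\neq\zeta$, we have $1<a<d$.

For $b\geq1$ and $c'\neq a$, let $Y_{b,c'}$ be the union of the impressions over the closure of $A_w$, where $w=a\,a^b\,c'$. This continuum satisfies the hypotheses of Lemma \ref{lem_collar}, with $c=a$. By Lemma \ref{lem_shrink}, $\diam Y_{b,c'}\to0$ as $b\to\infty$. Put
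\[
Y_b^-=\bigcup_{c'<a}Y_{b,c'},\qquad Y_b^+=\bigcup_{c'>a}Y_{b,c'}.
\]
These are continua whose diameters tend to zero. They satisfy $Y_b^\pm\cap Y_{b+1}^\pm\neq\emptyset$ and $f(Y^\pm_{b+1})\subset Y_b^\pm$. So, for each sign, the set of limit points of the sequence $(Y_b^\pm)$ is connected and consists of fixed points of $f$. Hence it is a single point $\beta^\pm$.

The closed arcs used above cover a punctured neighbourhood of $\xi$ in $\partial\D$. Iversen's theorem \cite[Chapter 5]{CL66} states that every boundary point of the cluster set at $\xi$ is a limit of points in cluster sets at $\theta\neq\xi$, with $\theta\to\xi$. So the boundary of $\Imp(\xi)$ is contained in $\{\beta^-,\beta^+\}$. Since $\Imp(\xi)\subset\partial U$ is connected and has empty interior, it is a point.
\end{proof}

\begin{prop}[All impressions are points]\label{prop_all}
For every $\xi\in\partial\D$, the impression $\Imp(\xi)$ is a point.
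\end{prop}

\begin{proof}
By Proposition \ref{prop_per}, we may assume that $\xi$ is not eventually periodic. Put $C=\Imp(\xi)$.

Suppose first that the orbit of $\xi$ under some iterate of $g$ is not dense in $\partial\D$. Choose $\zeta$ as in Proposition \ref{prop_access} outside the closure of that orbit, pass to a further iterate, and construct the puzzle of \ref{disc_puzzle}. The closure of the orbit of $\xi$ is forward invariant and omits $\zeta$, so it consists of regular points. By Lemma \ref{lem_avoid}, the union of their impressions is a compact subset of $S_1\cup\dots\cup S_d$. It contains the orbit of $C$. The itinerary of $C$ is that of $\xi$, and so it is not eventually periodic. By Theorem \ref{thm_BH}, $C$ is a point.

Suppose now that the orbit of $\xi$ is dense under every iterate of $g$. Choose any $\zeta$ as in Proposition \ref{prop_access} and construct its puzzle. Then $\xi$ is regular, and its itinerary $\alpha$ contains every finite word infinitely often. In particular, $\alpha$ is recurrent and not periodic. By Lemma \ref{lem_avoid}, $f^i(C)\subset S_{\alpha_i}\cap N(1)$ for all $i$.

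We apply Proposition \ref{prop_rec} with $\eta=\alpha$, taking for $I$ any prefix that is not constant. To verify (H), let $i$, $e$ and $Y$ be as in that condition. Then $\alpha[i,e)$ begins with a word $a\,c^b\,c'$, where $b\geq1$ and $c\neq c'$. Since $f^{b+1}(Y)\subset S_{c'}$, it follows from \eqref{eq_markov} that $f^b(Y)$ avoids $\partial S_{cc'}$. This connected set contains $f^{i+b}(C)$, which lies in $S_{cc'}$ by Lemma \ref{lem_avoid}. So $f^b(Y)\subset S_{cc'}$, and Lemma \ref{lem_collar} gives $\cp(Y,S_a)\leq c_*$. Thus (H) holds, and $C$ is a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The map $f$ sends a bounded Fatou component properly onto a bounded Fatou component. So the orbit of $U$ is bounded, and some image $U'=f^n(U)$ is a bounded periodic component. Let $\varphi$ and $\varphi'$ be Riemann maps of $U$ and $U'$. By Proposition \ref{prop_all}, applied to an iterate of $f$ that fixes $U'$, the map $\varphi'$ extends continuously to $\overline\D$.

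As $f^n\colon U\to U'$ is proper, $f^n\circ\varphi$ is the composition of a finite Blaschke product with $\varphi'$. So $f^n$ maps each cluster set of $\varphi$ to a point. These cluster sets are therefore points, and $\varphi$ extends continuously to $\overline\D$. By Lemma \ref{lem_pinch}, the extension is injective on $\partial\D$. Hence $U$ is a Jordan domain.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_dich}]
Theorem \ref{thm_main} shows that (a) implies (b), and (b) clearly implies (c). By \cite[Theorem 2.6]{BFR15}, if $U$ is an unbounded periodic Fatou component on which the iterates do not tend to infinity, then $\widehat\C\setminus U$ is not locally connected at any finite point of $\partial U$. So (c) implies (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_orbit}]
By \cite{DPU26,PRW26}, a Fatou component with bounded orbit is not wandering. So $U$ is eventually mapped onto a bounded periodic component. By the classification of periodic Fatou components, this is a Siegel disc or belongs to an attracting or parabolic basin. In the latter case, Theorem \ref{thm_main} applies.
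\end{proof}

\end{document}
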